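\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cO}{{\mathcal O}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem*{rmq}{Remark}


\begin{document}

\title{Complex structures on products with spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that every closed stably parallelizable manifold admits a complex structure after multiplication by a product of odd-dimensional spheres. All the spheres can be taken simply connected. The theorem applies to the moment-angle manifold of an arbitrary simplicial sphere, whereas the theory of LVMB manifolds covers only the starshaped ones. As in that theory, the manifolds are obtained as transversals to holomorphic flows. Our flows are not linear: they are built from two automorphisms of rational surfaces with positive entropy, each of which has two attracting fixed points.
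\end{abstract}

\section*{Introduction}

Hopf \cite{H} and Calabi and Eckmann \cite{CE} showed that a product of two odd-dimensional spheres is a complex manifold. Their examples are transversals to linear holomorphic flows. This point of view led to the LVM manifolds of L\'opez de Medrano, Verjovsky and Meersseman \cite{LV,Me}, and then to the LVMB manifolds of Bosio \cite{B}, whose topology can be very rich \cite{BM}. Tambour \cite{T} and Panov and Ustinovsky \cite{PU} determined the scope of the method: up to a product with circles, the moment-angle manifold $\cZ_K$ is complex when the simplicial sphere $K$ is starshaped, that is, when it underlies a complete fan. By Ishida's classification \cite{I}, this hypothesis is necessary if the complex structure is to be invariant under the torus.

Behind these works lies the problem of deciding which closed manifolds are complex. In real dimension at least six, no obstruction is known beyond the existence of an almost complex structure, but the available constructions apply to special families. Even products involving an even-dimensional sphere are delicate. For instance, Tang and Yan \cite{TY} treated $S^1\times S^7\times S^6$, and Gao, Tang and Yan \cite{GTY} recently treated the products of $S^4$ with an even-dimensional compact connected Lie group.

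The aim of this paper is to prove a general existence theorem, in which factors of Calabi--Eckmann type are allowed. It concerns the stably parallelizable manifolds, which are exactly those whose product with an odd-dimensional sphere is parallelizable. They include all products of spheres, all oriented $3$-manifolds and all closed hypersurfaces of Euclidean spaces.

The method is to realize a prescribed homotopy type as the basin of a compact attractor of a holomorphic flow. A hyperbolic zero of such a flow has even index, so the difficulty is to produce cells of odd dimension, and first of all an edge. We find the edge in the chaotic set which separates two sinks of a surface automorphism. This set carries unwanted homology, which disappears in a mapping torus, as in the work of Cappell and Shaneson \cite{CS}. The circle of the mapping torus is then killed by a version of Kodaira's logarithmic transformation. One of our two automorphisms is due to McMullen \cite{McM} and Bedford and Kim \cite{BK}. The other comes from Diller's method for quadratic maps preserving a cubic \cite{D}.

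In the first part, we pass from attractors to complex structures. The second part describes the two automorphisms. In the third and fourth parts, the first automorphism is used to build a flow on a manifold homotopy equivalent to $S^3\times S^3$. In the fifth part, the second automorphism provides the edge, and we assemble copies of the edge along a cubical complex.

Our results are the following.

\begin{thm}\label{main}
Let $M$ be a closed connected stably parallelizable smooth manifold, and let $k$ be the number of vertices of a triangulation of $M$. Then
\[
M\times (S^3)^{2k}\times S^q\times S^r
\]
admits a complex structure for every odd $r\geq 1$ and every sufficiently large $q$ such that $\dim M+q$ is odd.
\end{thm}

If $\dim M$ is odd, the theorem can be applied to $M\times S^3$. So in every case the product of $M$ with suitable simply connected odd-dimensional spheres is complex.

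\begin{thm}\label{ma}
Let $K$ be any simplicial sphere. The product of $\cZ_K$ with suitable simply connected odd-dimensional spheres is homeomorphic to a compact complex manifold. In other words, $K$ has a join $K'$ with boundaries of simplices such that $\cZ_{K'}$ admits a complex structure.
\end{thm}

We do not know whether the spheres can be omitted in even dimension, or replaced by circles.

\subsection*{Notations}

\begin{itemize}
\item Homology has integer coefficients, and $\D$ is the closed unit disk of $\C$.
\item A map between connected spaces is \emph{admissible} if it induces isomorphisms on $\pi_1$ and on homology. Between simply connected manifolds, such a map is a homotopy equivalence.
\item We often use the following consequence of the theorems of Mayer--Vietoris and van Kampen. A map $X_1\cup X_2\to X_1'\cup X_2'$ between unions of open sets is admissible if it restricts to admissible maps $X_j\to X_j'$ and $X_1\cap X_2\to X_1'\cap X_2'$.
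\item The \emph{flow} $\varphi_\tau$ of a holomorphic vector field is always taken in real time $\tau$.
\end{itemize}

\section{Traps and complex structures}

\begin{defn}
Consider a complex manifold with a holomorphic vector field. An open subset $U$ is a \emph{trap} if $\varphi_\tau$ is defined on $U$ and maps $U$ into itself for all $\tau\geq0$, and if there is a compact set $Q\subset U$ which is \emph{absorbing}: every point of $U$ has a neighbourhood whose image by $\varphi_\tau$ lies in $Q$ for all large $\tau$. Traps for an automorphism are defined in the same way, with its iterates.
\end{defn}

Products, finite unions and finite intersections of traps are traps. The last step of the next proof is the classical argument of \cite{LN}.

\begin{prop}\label{trap}
Let $P$ be a closed connected stably parallelizable manifold. Suppose that some stably parallelizable trap $U$, for a holomorphic vector field $\xi$, is homotopy equivalent to $P$. Then $P\times S^q\times S^r$ admits a complex structure for $r$ odd and for $q$ large with $\dim P+q$ odd.
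\end{prop}

\begin{proof}
Replace $U$ by $U\times\C^j$, with the field $-\sum w_i\partial_{w_i}$ on the second factor. Choose $j\geq2$ so that the real dimension becomes $\dim P+q+1$.

We may enlarge $Q$ so that it is forward invariant. Let $\psi\geq0$ be a smooth function vanishing exactly on $Q$, and put $\Lambda(x)=\int_0^\infty\psi(\varphi_\tau x)\,d\tau$. This function is smooth, vanishes exactly on $Q$, and has derivative $-\psi$ along the flow. Every orbit coming from outside a compact neighbourhood of $Q$ must cross the boundary of that neighbourhood. Hence $W=\{\Lambda\leq\varepsilon\}$ is compact for small $\varepsilon>0$. The flow is transverse to $\partial W$ and retracts the trap onto $W$. The set $A=\bigcap_{\tau\geq0}\varphi_\tau(W)$ lies in $\{w=0\}$, which has codimension at least $4$, and $W\setminus A\cong\partial W\times[0,\infty)$. So $\pi_1(\partial W)\to\pi_1(W)$ is an isomorphism.

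For $q$ large, a homotopy equivalence $P\to W$ is homotopic to an embedding. Its normal bundle is stably trivial, hence trivial. By excision and duality, the complement of an open tubular neighbourhood is an $h$-cobordism between $P\times S^q$ and $\partial W$. Since $\chi(S^r)=0$, its product with $S^r$ has zero torsion \cite{KSz}. Thus $P\times S^q\times S^r$ is diffeomorphic to $\partial W\times S^r$.

Finally, regard $S^r$ as the unit sphere of $\C^{(r+1)/2}$, with coordinates $\zeta_a$, and consider the holomorphic field $\xi+i\sum\zeta_a\partial_{\zeta_a}$. Its real flow is transverse to $\partial W$ and tangent to $S^r$. Its imaginary flow is transverse to $S^r$. So $\partial W\times S^r$, which has real codimension $2$, is transverse to a holomorphic foliation by curves. Local projections along the leaves give it a complex atlas.
\end{proof}

\section{Two automorphisms of rational surfaces}

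We put
\[
P(x)=x^{10}-x^9-x^7+x^6-x^5+x^4-x^3-x+1,\qquad P'(x)=P(x)-x^4(x-1)^2 .
\]
These polynomials are reciprocal, and $P(1)=P'(1)=-1$. The formula for $P'$ therefore shows that their resultant is $\pm1$.

\begin{prop}\label{surfaces}
There are two triples $(S,C,g)$ and $(S',C',g')$, each made of a smooth rational surface, an anticanonical curve and an automorphism preserving it, with the following properties.
\begin{enumerate}
\item $V=S\setminus C$ and $V'=S'\setminus C'$ are simply connected. Their reduced homology consists of free groups $J=H_2(V)$ and $J'=H_2(V')$, on which $g$ and $g'$ have characteristic polynomials $P$ and $P'$.
\item $V$ and $V'$ are traps for $g$ and $g'$.
\item Each of $g$ and $g'$ has two attracting fixed points off the curve. The basin of each point is isomorphic to $\C^2$, with a diagonal linear action.
\end{enumerate}
\end{prop}

In particular,
\begin{equation}\label{units}
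1-g_*^{-1},\qquad 1-g'_*,\qquad 1-g_*^{-1}\otimes g'_*\quad\text{are invertible on } J,\ J',\ J\otimes J'.
\end{equation}
The rest of the section proves the proposition. Decimal values are used only to check strict inequalities.

\subsection{The surfaces}

Let $\lambda=1.17628\ldots$ be the largest root of Lehmer's polynomial
\[
x^{10}+x^9-x^7-x^6-x^5-x^4-x^3+x+1 .
\]
By \cite{McM} (see also \cite{BK}), there is a surface $S$, obtained by blowing up ten distinct smooth points of a cuspidal plane cubic, with an automorphism $F$ as follows. It preserves the strict transform $C$ of the cubic. It acts on the orthogonal of $[C]$ in $H^2(S)$ with Lehmer's polynomial as characteristic polynomial. It multiplies the $2$-form $\eta$ with a simple pole on $C$ by $\lambda^{-1}$. We put $g=F^2$. We have $C^2=-1$, and the roots of $P$ are the squares of the roots of Lehmer's polynomial.

For the second surface, let $\theta=0.713639\ldots$ be the root in $(0,1)$ of $x^6-x^4-x^3-x^2+1$. Put
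\[
s_1=\theta-\theta^3,\quad s_2=1+\theta^2-\theta^4,\quad s_3=1-\theta^2,\quad \sigma=s_1+s_2+s_3,\quad t_i=1+\theta s_i .
\]
The equation of $\theta$ gives
\begin{equation}\label{orbit}
t_1=s_2,\qquad \theta^4t_2=s_3,\qquad \theta^4t_3=s_1,\qquad \theta(1-\theta)\sigma=2\theta-1 .
\end{equation}
In the plane with coordinates $(u,v)$, write $\rho=v-u^2$ and $\Pi=\prod_i(u-s_i)$. Define a rational map by
\[
u'=1+\theta u+\frac{\theta\,\Pi}{\rho},\qquad
\rho'=-\frac{\theta^2}{\rho^2}\prod_{i<j}\bigl(\rho+(u-s_i)(u-s_j)\bigr).
\]
On expanding, one finds that $\rho$, $\rho u'$ and $\rho v'$ are independent quadratic polynomials in $(u,v)$. They vanish at the points $s_1,s_2,s_3$ of the conic $\rho=0$, which we parametrize by $u$. So the map is a quadratic Cremona transformation with these base points. It contracts the line through $s_j$ and $s_k$ to the point $t_i$ of the conic, where $\{i,j,k\}=\{1,2,3\}$, and it multiplies $\eta'=du\wedge d\rho/\rho$ by $\theta$.

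Parametrize the line at infinity by minus the slope. The map exchanges the conic and this line: it sends the point $s$ of the conic to $\theta s-2-\theta\sigma$, and the point $w$ of the line to $\theta w+1+\theta\sigma$. By \eqref{orbit}, its square acts on the conic by $s\mapsto\theta^2s$. Hence the orbits of $t_1,t_2,t_3$ end at the base points $s_2,s_3,s_1$ and have $1,5,5$ points. Those on the conic are approximately
\[
1.250;\qquad 1.892,\ 0.964,\ 0.491;\qquad 1.350,\ 0.688,\ 0.350 .
\]
So the eleven points are distinct. Blowing them up gives a surface $S'$ on which the map is an automorphism $g'$. Let $C'$ be the strict transform of the union of the conic and the line. Its two components are tangent at one point and have self-intersection $-3$.

For these orbit lengths, permuted cyclically, the characteristic polynomial on $H^2(S')$ is (see \cite{D})
\[
x-x^{11}+(x-1)(x+1)(x^5+1)^2=(x^2-1)P'(x).
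\]
The factor $x^2-1$ comes from the two components of $C'$.

In both surfaces, each component of the curve is met once, transversally, by an exceptional curve which misses the other component, if there is one. So the meridians, which normally generate the fundamental group of the complement, are trivial. Also, the restriction from $H^2$ of the surface to $H^2$ of the curve is onto. By Lefschetz duality, the reduced homology of the complement is the orthogonal of the components. This proves (1).

\subsection{The curves are repelling}

We treat $g$ and $g'^2$ together. The map multiplies the $2$-form by a number $d\in(0,1)$, equal to $\lambda^{-2}$ or $\theta^2$. Taking residues, we see that it acts on the smooth part of each component, a copy of $\C$, by an affine map with multiplier $d$. So each component contains two fixed points, one of which is the singular point.

At the singular point, the eigenvalues are $d^{-2},d^{-3}$ for the cusp and $d^{-1},d^{-2}$ for the tangency. A local equation of the curve is multiplied by the Jacobian divided by $d$, that is, by $d^{-6}$ or $d^{-4}$. The line bundle of the curve has degree $-1$ on each component. Its multiplier at a smooth fixed point is therefore $d^{-7}$ or $d^{-5}$.

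All these multipliers are larger than $1$, and an orbit in the curve spends a bounded time away from the fixed points. Hence, near the curve, some iterate at least doubles the norm of a section defining the curve. This proves (2). It also shows that a neighbourhood of $C$ converges uniformly to $C$ under the iterates of $g^{-1}$.

\subsection{The attracting points}

The class of a curve fixed pointwise by $g$ is a multiple of $[C]$, because $P(1)\neq0$. Such a curve would have negative intersection with $C$, so it would equal $C$, which is not fixed pointwise. Thus the fixed points of $g$ are isolated.

The Lefschetz numbers of $F$ and $g$ are $2$ and $4$, and the two fixed points on $C$ are simple. So the remaining fixed points of $g$ are two simple points $p_1,p_2\in V$, exchanged by $F$. At both points, $Dg$ has determinant $d=\lambda^{-2}=0.72273\ldots$ and the same trace $T$. The holomorphic Lefschetz formula reads
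\[
\frac1{(1-d^{-2})(1-d^{-3})}+\frac1{(1-d)(1-d^{-7})}+\frac2{1+d-T}=1 .
\]
The first two terms are approximately $0.6632$ and $-0.4141$. So $T\approx-0.941$, and the eigenvalues are approximately $-0.470\pm0.708\,i$.

For $g'$, put $\beta=(1-\theta)u-1$. The formulas show that $(u,\rho)$ is fixed when $\rho=\theta\Pi/\beta$ and
\[
\theta(u-s_1)(u-s_3)+(u-t_2)(u-t_3)=0 .
\]
This gives two points of $V'$, with $u\approx1.1211\pm0.5527\,i$. At these points the determinant is $\theta$, and the trace is
\[
1+\theta+\beta\sum_i\Bigl(\frac1{u-s_i}-\frac1{u-t_i}\Bigr)\approx-0.613 .
\]
The eigenvalues are approximately $-0.307\pm0.787\,i$.

All four points are attracting, with distinct and non-resonant eigenvalues. Poincar\'e's linearization theorem gives (3). \qed

\section{Smoothing of the first surface}

The class $[C]$ is invariant, so it would survive in a mapping torus. We remove it by contracting $C$, and we recover a manifold by deforming the singular surface.

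\begin{prop}\label{wall}
There is a complex manifold $\cS$ with an automorphism $h$ and two fixed points $p_1,p_2$, whose stable manifolds are closed, with the following properties.
\begin{enumerate}
\item Near $p_j$ there are coordinates $(x,f)\in\C^2\times\C^\ell$ in which the stable manifold is $\{x=0\}$ and
\[
h(x,f)=\bigl(Lx+O(|x||f|),\ Hf+O(|f|^2)\bigr).
\]
Here $L$ is diagonal and expanding, and $H$ is contracting.
\item The complement $Y$ of the two stable manifolds is a simply connected trap for $h$.
\item The reduced homology of $Y$ consists of $H_2(Y)=J$, on which $h$ acts as $g^{-1}$, and $H_3(Y)=\Z$. The latter is generated by a small sphere in $\{f=0\}$ around either $p_j$.
\end{enumerate}
\end{prop}

\begin{proof}
Contract $C$ to a point $o$ of a normal compact surface $\bar S$. The curve $C$ has arithmetic genus $1$ and $C^2=-1$, so $o$ is a hypersurface double point \cite[Theorem 3.13]{L}. The form $\eta$ trivializes the dualizing sheaf. The map $g^{-1}$ induces an automorphism $h$ of $\bar S$ whose iterates converge uniformly to $o$ near $o$. By Cauchy's estimates, its eigenvalues on the Zariski tangent space at $o$ have modulus less than $1$.

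By Serre duality, $H^2(\bar S,T_{\bar S})$ is dual to $H^0(V,\Omega^1)$, which $\eta$ identifies with the space of vector fields on $V$. Such a field extends to $\bar S$ and lifts to the minimal resolution $S$ \cite{BW}. It then comes from a field on $\PP^2$ which is tangent to the cubic and vanishes at ten of its smooth points. So it is zero, and $H^2(\bar S,T_{\bar S})=0$.

This vanishing implies that the semi-universal deformation $\pi$ of $\bar S$ \cite{G} has a smooth base, which maps submersively to the base of the semi-universal deformation of the singularity \cite{BW,Ma}. Since $o$ is a hypersurface singularity, the total space of $\pi$ is smooth. By semi-universality, $h$ extends to an automorphism of the germ of the family.

The differential $d\pi_o$ has a one-dimensional cokernel, on which $h$ acts by some number $\mu$. The quadratic part of the equation of $\bar S$ at $o$ is a nonzero equivariant quadratic map from $\ker d\pi_o$ to this cokernel. Hence $|\mu|<1$. It follows that the stable manifold of $h$ in the base is transverse to $\pi$, so its preimage is smooth.

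Take a small ball in this stable manifold which is mapped into itself. Then $h$ embeds the preimage of the ball into itself, and we let $\cS$ be the inductive limit. It is a complex manifold with an automorphism $h$ and a proper equivariant map to a base whose origin attracts every orbit. The inclusion of the central fibre $\bar S$ is a homotopy equivalence.

The points $p_j$ are repelling in $\bar S$, so their stable manifolds in $\cS$ are sections over the base. Take coordinates $f$ on the base, and coordinates $x$ which vanish on the section and linearize $h$ on $\bar S$. This gives (1).

The complement in $\bar S$ of two small balls around the $p_j$ is mapped into its own interior. The same holds for a thin compact neighbourhood of this set in $\cS$. An orbit which never enters that neighbourhood eventually stays close to some $p_j$, so it lies on a stable manifold. Thus $Y$ is a trap.

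Finally, $\bar S$ is simply connected, and its reduced homology consists of $H_2=H_2(S)/[C]=J$ and $H_4=\Z$. Removing the two sections from $\cS$ has the same effect on $\pi_1$ and on homology as removing the two points from $\bar S$. This gives the remaining assertions.
\end{proof}

\section{A trap homotopy equivalent to $S^3\times S^3$}

Let $E=\C/(\Z+i\Z)$, with generators $e_1=1$ and $e_2=i$ for the lattice. Let $B_0$ be the quotient of $Y\times\C$ by
\[
e_1:(y,z)\mapsto(h(y),z-1),\qquad e_2:(y,z)\mapsto(y,z-i),
\]
endowed with the field $\xi=(1+i)\partial_z$. Its time-one map is $(y,z)\mapsto(h(y),z)$, so $B_0$ is a trap. For $j=1,2$, we are going to add a divisor $D_j$ near $p_j$ which kills the loop $e_j$. Throughout, $j'$ denotes the other index.

\subsection{The divisors}

We begin with the \emph{linear model} at $p_j$, in which $h$ is replaced by $(L,H)$ and $Y$ by $\{x\neq0\}$. If $j=1$, let $a$ be a block diagonal logarithm of $(L,H)$, diagonal on the first block, and put $\omega=e^{-2\pi iz}$. If $j=2$, put $a=0$ and $\omega=e^{2\pi z}$. For integers $N\gg n\gg0$, set
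\[
(x',f')=e^{za/e_j}(x,f),\qquad X=\omega^{-n}x',\qquad \Phi=\omega^{-N}f'.
\]
The functions $X,\Phi,\omega$ are coordinates on the quotient by $e_j$. The other generator acts by
\[
\nu:(X,\Phi,\omega)\mapsto\bigl(e^{2\pi n}R_1X,\ e^{2\pi N}R_2\Phi,\ e^{-2\pi}\omega\bigr),
\]
where $R_1$ is diagonal and the matrices $R_1,R_2$ do not depend on $n$ and $N$.

Fix $n$ large. Then $\nu$ expands $X$, so it acts freely and properly on $(\C^2\setminus0)\times\C^\ell\times\C$. The quotient is the linear model together with a divisor $D_j=\{\omega=0\}$. The field $\xi$ is linear in these coordinates, so it extends.

Suppose that $X$ stays in a compact subset of $\C^2\setminus0$, that $\Phi$ is bounded, and that $|\omega|$ is about $e^{-2\pi m}$. Applying $\nu^{-m}$ brings $z$ back to a bounded region, where
\begin{equation}\label{size}
x\to0\ \text{ as } m\to\infty,\qquad |f|=O\bigl(e^{-(2\pi N-c)m}\bigr).
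\end{equation}
Here and below, $c$ denotes constants independent of $N$. So points tending to $D_j$ tend to the torus $\{p_j\}\times E$, which has been removed.

\begin{prop}\label{fill}
For $N$ large, $D_j$ can be added to $B_0$ so that $B_j=B_0\cup D_j$ is a complex manifold, to which $\xi$ extends holomorphically. Moreover, $B_j$ is a trap.
\end{prop}

\begin{proof}
Interpolating with a cut-off function of $\mathrm{Re}\,z$ between the identity and $h\circ(L,H)^{-1}$, we obtain a diffeomorphism between neighbourhoods of $\{p_j\}\times E$ in the linear and in the true suspension. It preserves $z$ and $\{x=0\}$, it is holomorphic for fixed $z$, and it is the identity on $\{f=0\}$. We use it to attach $D_j$ to $B_0$. The result is Hausdorff, by \eqref{size}.

Transport the true complex structure to the linear model. Its vectors of type $(0,1)$ are spanned by $\partial_{\bar x}$, $\partial_{\bar f}$ and $\partial_{\bar z}+\Theta$, where $\Theta$ is smooth in $z$, holomorphic in $(x,f)$, and of the form
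\[
\Theta=O(|x||f|)\,\partial_x+O(|f|^2)\,\partial_f .
\]
The true vector field differs from the linear one by a term of the same form.

Now pass to the coordinates $(X,\Phi,\omega)$. The map $\nu^m$ multiplies the $x$-components by at most $e^{cm}$, and the $f$-components by at most $e^{(2\pi N+c)m}$. By \eqref{size}, all components of $\Theta$ become $O(|\omega|^{N-c})$. Each derivative costs at most a fixed power of $|\omega|$, and $\partial_{\bar z}$ is a constant multiple of $\bar\omega\,\partial_{\bar\omega}$. So, for $N$ large, the complex structure and the vector field extend across $D_j$ with as many continuous derivatives as we wish, and they agree with the linear ones to high order along $D_j$. The extended structure is integrable by continuity. By the Newlander--Nirenberg theorem with finite regularity \cite{NW}, it is a complex structure. The field is holomorphic by continuity.

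In the linear model, the time-one map is
\[
(X,\Phi,\omega)\mapsto(LX,H\Phi,\omega).
\]
Let $r_1,r_2$ be the moduli of the entries of $e^{2\pi n}R_1$, and define $\kappa(X)$ by $\sum|X_i|^2r_i^{-2\kappa}=1$. Then $\nu$ increases $\kappa$ by $1$. Since $n$ is large, we have
\begin{equation}\label{kappa}
0<\varepsilon_0\leq\kappa(LX)-\kappa(X)\leq\tfrac12
\end{equation}
for some constant $\varepsilon_0$. The quantities
\[
\|\Phi\|=\bigl|(e^{2\pi N}R_2)^{-\kappa}\Phi\bigr|,\qquad \|\omega\|=e^{2\pi\kappa}|\omega|
\]
are invariant under $\nu$. For $N$ large, the time-one map uniformly contracts the first and expands the second.

After averaging these norms along the flow, we get a compact neighbourhood $\cN_j=\{\|\Phi\|\leq1,\ \|\omega\|\leq\varepsilon\}$ of the Hopf surface $D_j\cap\{\Phi=0\}$. The true flow can leave $\cN_j$ only through $\{\|\omega\|=\varepsilon\}$, which is a compact subset of $B_0$. Every point of $D_j$ has a neighbourhood which enters $\cN_j$ in bounded time. So an absorbing set for $B_j$ is the union of $\cN_j$, of the closure of the forward orbit of its exit set, and of an absorbing set for $B_0$.
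\end{proof}

The union $B=B_1\cup B_2$, taken along $B_0$, is therefore a trap.

\subsection{The homotopy type}

\begin{prop}\label{type}
$B$ is homotopy equivalent to $S^3\times S^3$.
\end{prop}

\begin{proof}
We have $B_0\cong Y_h\times S^1$, where $Y_h$ is the mapping torus of $h$. The small spheres around $p_j$ form a subspace $\Sigma_j\subset Y_h$, which we identify with $S^3\times S^1$ by means of the logarithm of $L$. By \eqref{units} and the Wang sequence, $J$ contributes nothing to the homology of $Y_h$. So both inclusions $\Sigma_j\to Y_h$ are admissible.

In particular, there is no obstruction to extending the projection $\Sigma_1\to S^3$ to a map $Y_h\to S^3$. Together with the projection to $E$, this gives an admissible map $B_0\to S^3\times E$. It is a homotopy equivalence on each $\Sigma_j\times S^1$.

A tubular neighbourhood of $D_j$ retracts onto a disk bundle over the Hopf surface, with boundary $\Sigma_j\times S^1$. The boundaries of the disks are the circles on which $X$ is constant. Along such a circle, $z$ describes the loop $\pm e_j$, and the coordinate in $S^3$ is multiplied by $e^{in\vartheta}$, $0\leq\vartheta\leq2\pi$. This loop of scalar matrices is null-homotopic in $SO(4)$, and $\pi_2(SO(4))=0$. So the disk bundle is the product of $S^3$ with the solid torus $T_j$ bounded by $E$ in which $e_j$ is a meridian.

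Our map to $S^3$ is constant along $e_1$ on $\Sigma_1\times S^1$, and constant along $e_2$ everywhere. It therefore extends, up to homotopy, to admissible maps $B_j\to S^3\times T_j$. These glue to an admissible map from $B$ to $S^3\times(T_1\cup T_2)=S^3\times S^3$.
\end{proof}

\section{Construction of the complex structures}

\subsection{The edge}

\begin{prop}\label{edge}
There are a trap $G$, two disjoint traps $A_0,A_1\subset G$, and a map $G\to B$ which is a homotopy equivalence on each of $G$, $A_0$ and $A_1$.
\end{prop}

\begin{proof}
Let $U_0,U_1\subset V'$ be the basins of the two attracting points of $g'$. Let $G_0$ be the quotient of $Y\times V'\times V'\times\C$ by
\begin{align*}
e_1&:(y,v_1,v_2,z)\mapsto(h(y),g'(v_1),v_2,z-1),\\
e_2&:(y,v_1,v_2,z)\mapsto(y,v_1,g'(v_2),z-i),
\end{align*}
with the field $(1+i)\partial_z$. It is a bundle over $B_0$. The time-one map is $(h,g',g')$, so $G_0$ is a trap. It remains a trap if either $v_j$, or both, is restricted to $U_0$ or $U_1$.

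We extend over $D_j$ the part of $G_0$ where $v_j\in U_0$. The coordinate $v_{j'}$ is invariant under $e_j$ and needs no change. Identify $U_0$ with $\C^2$, let $b$ be a diagonal logarithm of $g'$ on it, and put
\[
\hat v_j=\omega^{-N}e^{zb/e_j}v_j .
\]
This coordinate is invariant under $e_j$. It is holomorphic for the true complex structure, because $z$ is. The coordinates $(\hat v_j,v_{j'})$ thus define a holomorphic bundle with fibre $U_0\times V'$ over a neighbourhood of $D_j$, to which the vector field extends.

Let $G$ be the union of $G_0$ and these two bundles. It is Hausdorff, since it maps to $B$ and two points with the same image lie in one of the three bundles. Put
\[
A_0=\{v_1\in U_0,\ v_2\in U_0\},\qquad A_1=A'\cup A'',\quad A'=\{v_1\in U_1\},\quad A''=\{v_2\in U_1\}.
\]
By construction, $v_j$ belongs to $U_0$ over $D_j$. So $A_0$ lies over $B$, $A'$ over $B_2$, $A''$ over $B_1$, and $A'\cap A''$ over $B_0$. Clearly $A_0\cap A_1=\emptyset$.

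\smallskip
\emph{These sets are traps.} Follow an orbit while it lies over $\cN_j$. The coordinate $\hat v_j$ transforms like an additional component of $\Phi$, so it is contracted if $N$ is large enough. The time-one map applies $g'$ to $v_{j'}$. Bringing $X$ back to a fundamental domain by $\nu^{-1}$ applies $g'^{-1}$, but by \eqref{kappa} this happens at most half of the time. So $v_{j'}$ is moved by powers of $g'$ which tend to $+\infty$. Recall that $V'$, $U_0$ and $U_1$ are traps.

Consequently, among the orbits starting near a given point over $D_j$, those which stay long enough over $\cN_j$ enter a fixed compact set. They can leave it only through a fixed compact subset of $G_0$. The other orbits reach a compact subset of $G_0$ in bounded time. As in Proposition \ref{fill}, we conclude that $G$, $A_0$, $A'$ and $A''$ are traps.

\smallskip
\emph{The projections are admissible.} Consider $G_0$ and $B_0$ as bundles over $E$. Their fibres are simply connected, and the homology of the fibre of $G_0$ is
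\[
H_*(Y)\otimes(\Z\oplus J')\otimes(\Z\oplus J').
\]
The homology of $E$ with coefficients in a module vanishes as soon as $1-e_1$ or $1-e_2$ is invertible on the module. By \eqref{units}, $1-e_2$ is invertible on every summand containing the second copy of $J'$. The summands containing only the first copy are of the form $J'$ or $J\otimes J'$, and $1-e_1$ is invertible on them. So $G_0\to B_0$ is admissible.

The same argument applies if factors $V'$ are replaced by $U_0$ or $U_1$. It also applies to the bundles with fibre $U_0\times V'$ over a tubular neighbourhood of $D_j$, punctured or not. Indeed, up to homotopy these bases are $S^3\times E$ and $S^3\times T_j$, and $e_{j'}$ acts on $J'$ by $g'$.

By gluing, the maps $G\to B$, $A_0\to B$, $A'\to B_2$, $A''\to B_1$ and $A'\cap A''\to B_0$ are admissible. Gluing the last three shows that $A_1\to B$ is admissible. Since $B$ is simply connected, the proposition follows.
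\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $K$ be a triangulation of $M$ with vertices $1,\dots,k$. For faces $\emptyset\neq\alpha\subset\beta$ of $K$, consider the face of $[0,1]^k$ on which the $i$-th coordinate is $0$ for $i\in\alpha$ and $1$ for $i\notin\beta$. These faces form the standard cubical subdivision of $K$ (see \cite{BP}).

Replace $0$, $1$ and $[0,1]$ by $A_0$, $A_1$ and $G$. That is, put
\[
U_{\alpha\beta}=\prod_{i\in\alpha}A_0\times\prod_{i\in\beta\setminus\alpha}G\times\prod_{i\notin\beta}A_1\subset G^k,
\qquad U=\bigcup_{\alpha\subset\beta}U_{\alpha\beta}.
\]
Then $U$ is a trap. Since $A_0$ and $A_1$ are disjoint, the open sets $U_{\alpha\beta}$ intersect exactly as the corresponding cubes do. So $U$ is their homotopy colimit over the poset of cubes. The projections $U_{\alpha\beta}\to B^k$ are compatible homotopy equivalences, by Proposition \ref{edge}. Hence, by Proposition \ref{type},
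\[
U\simeq M\times B^k\simeq M\times(S^3)^{2k}.
\]

Every real vector bundle on $S^3\times S^3$ is stably trivial, because $\pi_2(O)=\pi_5(O)=0$. So $G$ is stably parallelizable, and so is the open subset $U$ of $G^k$. We apply Proposition \ref{trap} to $P=M\times(S^3)^{2k}$. \qed

\subsection{Moment-angle manifolds}

Let $K$ be a triangulated $(n-1)$-sphere with vertices $1,\dots,m$. Recall that
\[
\cZ_K=\bigl\{z\in\D^m\ :\ \{i:|z_i|<1\}\in K\bigr\}
\]
is a closed topological manifold of dimension $m+n$ \cite{BP}. Ghost vertices would only multiply it by circles. Smooth structures on these manifolds are studied by Choi and Jang \cite{CJ}. We include the short argument that we need.

\begin{prop}
$\cZ_K$ has a stably parallelizable smooth structure.
\end{prop}

\begin{proof}
The map $(z,s)\mapsto(s(1-|z|),sz)$ is a homeomorphism from $\D\times(0,\infty)$ onto the complement of the origin in $[0,\infty)\times\C$. Applied to each coordinate, it identifies $\cZ_K\times(0,\infty)^m$ with an open subset of
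\[
\bigl\{y\in[0,\infty)^m\ :\ \{i:y_i>0\}\in K\bigr\}\times\C^m .
\]
The first factor is the open cone over $K$, which is homeomorphic to $\R^n$. So $\cZ_K\times\R^m$ is homeomorphic to an open subset of $\R^{n+2m}$.

If $m+n\geq5$, the product structure theorem \cite{KS} gives a smooth structure on $\cZ_K$ for which $\cZ_K\times\R^m$ is diffeomorphic to this open subset. The only other case is $\cZ_K=S^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ma}]
Apply Theorem \ref{main} with $r=3$, to $\cZ_K$ if its dimension is even and to $\cZ_K\times S^3$ otherwise. Then $q$ is odd. The second assertion follows because $S^{2a+1}$ is the moment-angle manifold of the boundary of the $a$-simplex, and joins correspond to products.
\end{proof}

\begin{rmq}
Links in a starshaped sphere are starshaped. So if $K$ is not starshaped, neither is $K'$. By \cite{I}, the complex manifold $\cZ_{K'}$ then carries no complex structure invariant under its coordinate torus.
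\end{rmq}

\end{document}
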